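\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[DIV=10]{typearea}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Isomorphisms of $C^*$-algebras of torsion-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer in the negative the question of whether every torsion-free group is determined by its reduced $C^*$-algebra. There are continuum many pairwise non-isomorphic, finitely generated, left-orderable, elementary amenable groups that all have the same $C^*$-algebra. In the other direction, we use normalisers of a diagonal subalgebra to show that every crystallographic group, and so every finitely generated torsion-free virtually abelian group, is determined by its $C^*$-algebra.
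\end{abstract}

\section{Introduction}

A discrete group $G$ is \emph{$C^*$-superrigid} if every group $H$ with $C_r^*(H)\cong C^*_r(G)$ is isomorphic to $G$. Torsion is an obvious obstacle, as $\Z/4$ and $\Z/2\times\Z/2$ show. The $C^*$-superrigidity problem asks whether it is the only one: is every torsion-free group $C^*$-superrigid? See the introduction of \cite{ER} for a discussion.

We show that the answer is no. Every countable torsion-free amenable group embeds in a finitely generated torsion-free amenable group whose $C^*$-algebra is isomorphic to one fixed algebra. We also show that the answer is yes for finitely generated virtually abelian groups.

\subsection{Motivation and historical background}
Higman \cite{Hig} recovered a group from its group ring when the ring has only trivial units. Carlsen and Rout \cite{CR} extended this to ample groupoids. They cut a normaliser of the diagonal down by diagonal elements until only the group ring of an isotropy group remains. If this ring has no zero-divisors and only trivial units at a dense set of points, continuity forces the normaliser to be supported on a bisection. The partial homeomorphisms defined by normalisers then give back the groupoid. For $C^*$-algebras, the corresponding results are due to Renault \cite{Ren} for generically trivial isotropy, and to Carlsen, Ruiz, Sims and Tomforde \cite{CRST} for torsion-free abelian isotropy. Whether one can go further is, already for a one-point unit space, the superrigidity problem.

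The earlier results on that problem known to us are all positive. They cover torsion-free abelian groups \cite{Sch}, finitely generated torsion-free two-step nilpotent groups \cite{ER}, free nilpotent groups \cite{Om}, and certain amalgamated free products \cite{CI}. Some Bieberbach groups were treated in unpublished work of Knuby, Raum, Thiel and White. Chan, Lippert, Moutzouris and Weld \cite{CLMW} proved that being crystallographic and the order of the point group are $C^*$-invariants, and that the two-dimensional crystallographic groups are $C^*$-superrigid.

\subsection{Presentation of the results}
Our proofs resemble the method of \cite{CR} in two ways.

In Section~\ref{sec:rigid} we prove that crystallographic groups of every dimension are $C^*$-superrigid (Theorem~\ref{thm:rigid}). We compare normalisers over the dense set of points with trivial isotropy, where they differ by scalar functions, and extend the comparison by continuity. The role of trivial units is played by the fact that every unitary of $C^*(\Z^n)$ is homotopic to a unique group element. The isomorphism is not assumed to preserve a diagonal, and the main work is to control it near points with isotropy.

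In Section~\ref{sec:flex} we construct the counterexamples (Theorem~\ref{thm:main}). We cut an arbitrary positive element down to a diagonal one, and move diagonal elements around with normalisers. This reduces Cuntz comparison to packing open sets, and proves that the augmentation ideals of certain simple groups absorb the Jiang--Su algebra. The isomorphisms then come from the classification theorems quoted in Theorem~\ref{thm:tools}. The groups are assembled from classical constructions: Hall's wreath powers \cite{H62}, the mitoses of Baumslag, Dyer and Heller \cite{BDH}, and the embedding trick of Neumann and Neumann \cite{NN}.

We also obtain $C^*$-simple counterexamples, and show that the groupoid reconstruction theorem of \cite{CR} has no $C^*$-analogue under the same hypothesis on isotropy (Corollary~\ref{cor:main}).

\section{Group $C^*$-algebras and the Razak--Jacelon algebra}

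This section fixes notation and states the outside results on which Section~\ref{sec:flex} depends.

\subsection{Group $C^*$-algebras}
For an amenable group $G$ we write $C^*(G)=C^*_r(G)$. The canonical trace is $\tr$, and the kernel of the trivial representation is $I(G)$. Thus $C^*(G)$ is the unitisation of $I(G)$.

We write $\precsim$ for Cuntz subequivalence and $[a]$ for the Cuntz class of a positive element $a$. Recall that $\|a-b\|<\epsilon$ implies $(a-\epsilon)_+\precsim b$. If $a\precsim b^{\oplus M}$ over a subalgebra $B$, and $r\ge0$ commutes with $B$, then $[ar]\le M[br]$.

Let $D\le G$ be countable abelian and let $Y\subseteq\widehat D$ be open. We write $[Y]$ for the class in $C^*(G)$ of a positive function whose open support is $Y$. It is monotone and subadditive in $Y$, and additive on disjoint sets. It does not change if we conjugate by an element of $G$, or replace $Y$ by its preimage in the dual of a larger abelian subgroup. We use the same letter for such a preimage.

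\subsection{Classification results}
A $C^*$-algebra is \emph{monotracial} if it has a tracial state of which every densely defined lower semicontinuous trace is a multiple. The Razak--Jacelon algebra $\W$ is simple, nuclear, monotracial and $KK$-contractible \cite{Jac}. We write $\ZZ$ for the Jiang--Su algebra.

\begin{theorem}\label{thm:tools}
Let $A$ be a separable, simple, nuclear, infinite-dimensional $C^*$-algebra.
\begin{enumerate}
\item \textup{(\cite{CLS}; the condition is from \cite{AGJP}.)} Suppose that for all $n\ge2$, $\epsilon>0$, finite $\mathcal X\subseteq A$ and $a,b\in A_+$ with $b\ne0$, there is a completely positive contractive order zero map $\varphi:M_n\to A$ such that
\[(a^2-a\varphi(1)a-\epsilon)_+\precsim b,\]
and $\|[\varphi(m),x]\|<\epsilon$ for all contractions $m\in M_n$ and all $x\in\mathcal X$. Then $A$ is $\ZZ$-stable.
\item \textup{(\cite{EGLN} with \cite{CE}.)} If $A$ is $\ZZ$-stable, monotracial and $KK$-contractible, then $A\cong\W$.
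\item \textup{(\cite{Sz}.)} If $A$ is $\ZZ$-stable and monotracial, then every crossed product $A\rtimes\Z$ is $\ZZ$-stable.
\end{enumerate}
Let $B$ be a separable nuclear $C^*$-algebra which satisfies the UCT and embeds in $\W$.
\begin{enumerate}\setcounter{enumi}{3}
\item \textup{(\cite{LN}.)} Essential extensions $0\to\W\to E\to B\to0$ are classified up to unitary equivalence by their classes in
\[KK(B,M(\W)/\W)\cong\operatorname{Hom}(K_0(B),\R).\]
\end{enumerate}
\end{theorem}

\section{Recovering a crystallographic group from its $C^*$-algebra}\label{sec:rigid}

A group $G$ is \emph{crystallographic} if it has a self-centralising normal subgroup $A\cong\Z^n$ of finite index. These are exactly the finitely generated virtually abelian groups with no non-trivial finite normal subgroup. Our aim in this section is the following result.

\begin{theorem}\label{thm:rigid}
Let $G$ be a crystallographic group and $H$ a discrete group. The following are equivalent.
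\begin{enumerate}
\item $G\cong H$.
\item $C^*_r(G)\cong C^*_r(H)$.
\end{enumerate}
\end{theorem}

Only $(2)\Rightarrow(1)$ needs proof, so we fix an isomorphism $\phi:C^*_r(G)\to C^*_r(H)$. We first recover the action of $G/A$ on $A$ (Proposition~\ref{pro:lift}), and then the extension class.

\subsection{The normalisers of $C^*(A)$}
Put $F=G/A$, $N=|F|$ and $T=\widehat A$. Choose lifts $\tilde f\in G$ of the elements $f\in F$, and write $\tilde f\tilde g=\omega(f,g)\widetilde{fg}$. We regard elements of $A$ as functions $T\to\T$. The elements with finite conjugacy class are those of $A$, so the centre of $C^*(G)$ is $C(T/F)$.

The induced representations $\pi_\chi=\operatorname{Ind}_A^G\chi$ act on $\C^N$ and depend continuously on $\chi\in T$. Right translation by the normaliser $\tilde f$ gives a unitary intertwiner $\rho_f(\chi)$ from $\pi_\chi$ to $\pi_{f\chi}$. It is continuous in $\chi$, and
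\begin{equation}\label{eq:rho}
\rho_f(g\chi)\rho_g(\chi)=\overline{\omega(f,g)(fg\chi)}\,\rho_{fg}(\chi).
\end{equation}
Let $F_\chi$ be the stabiliser of $\chi$. The matrices $\rho_f(\chi)$, $f\in F_\chi$, form a basis of the commutant $B_\chi$ of $\pi_\chi$, and have trace zero for $f\neq1$. The fibre of $C^*(G)$ over $F\chi\in T/F$ is a twisted crossed product $C(F\chi)\rtimes F$. It has dimension $N^2/|F_\chi|$, and $\pi_\chi$ represents it faithfully.

The first assertion of the next lemma is also in \cite{CLMW}. Primes denote the objects attached to $H$.

\begin{lemma}\label{lem:centre}
The group $H$ is crystallographic, $N'=N$, and $\phi$ induces a homeomorphism $\bar h:T/F\to T'/F'$ which preserves the orders of stabilisers.
\end{lemma}

\begin{proof}
The algebra $\C H\subseteq C^*_r(H)$ satisfies a polynomial identity, so $H$ is virtually abelian \cite[Chapter~5]{Pas}. As $T/F$ is connected, $H$ has no non-trivial finite normal subgroup. Its FC-centre $A'$ is therefore torsion-free abelian, of finite index, and self-centralising. The centre of $C^*(H)$ is $C(T'/F')$, which gives $\bar h$.

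The group $T'$ is connected, so its proper closed subgroups are nowhere dense. Hence $F'$ acts freely on a dense open subset of $T'$. It follows that $T'$ is locally Euclidean at some point, so it is a torus. The remaining assertions follow by comparing the dimensions of fibres.
\end{proof}

\subsection{A homeomorphism of unit spaces}
Let $\ft\cong\R^n$ be the universal cover of $T$. The group $\Pi=\pi_1(T)\rtimes F$ acts on it by Euclidean isometries, with quotient $T/F$. For $x\in\ft$, let $c(x)$ be the codimension of the fixed space of the stabiliser $\Pi_x$. Put $\ft_k=\{c\le k\}$, and let $T_k$ be its image in $T$.

Thus $T_0$ is the free part, and $T_1\setminus T_0$ consists of the points whose stabiliser is generated by one reflection. We call these \emph{mirror points}. On $T_2\setminus T_1$, the stabiliser is a cyclic rotation group or a dihedral group. The set $\ft_2$ is simply connected, so $\pi_1(T_2)=\pi_1(T)$ and $H^1(T_2;\Z)=A$. The next proof is the usual description of an orbifold fundamental group by strata of codimension at most two.

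\begin{proposition}\label{pro:lift}
There are an isomorphism $F\cong F'$ and an equivariant homeomorphism $T_2\to T_2'$ covering $\bar h$. In particular, $A\cong A'$ as modules.
\end{proposition}

\begin{proof}
Near the image of $x$ in $T/F$, the points whose stabiliser has order $|\Pi_x|$ form a manifold of dimension $n-c(x)$. Hence $n=n'$ and $\bar h$ preserves $c$.

Call an open embedding of a connected open subset of $\ft_2$ into $\ft'$ a \emph{lift} if it covers $\bar h$. We show that lifts exist near each $x\in\ft_2$. Near the image of $x$, the quotient is a manifold with boundary, and $x$ gives a boundary point exactly when $\Pi_x$ contains a reflection. So corresponding stabilisers have the same type and order. If they are generated by reflections, then $\bar h$ is locally a homeomorphism of closed chambers which matches their walls, and we extend it by reflection. If they are rotation groups of order $m$, both quotient maps are locally the $m$-fold cyclic cover branched along the singular stratum, and $\bar h$ lifts by covering theory.

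Two lifts with the same domain differ by an element of $\Pi'$. Indeed, a homeomorphism between connected open subsets of $\ft_2'$ which preserves each orbit agrees with an element of $\Pi'$ on each component of the free part. On the two sides of a mirror, these elements are equal or differ by the reflection. Injectivity excludes the second case, and removing the stratum of codimension two does not disconnect the domain.

The germs of lifts therefore form a covering space of $\ft_2$, and a global section gives a map $\ft_2\to\ft_2'$. The same construction applies to $\bar h^{-1}$, and the two composites are elements of $\Pi$ and $\Pi'$. So our map is a homeomorphism, and it conjugates $\Pi$ to $\Pi'$. It matches the translation subgroups, as these are the FC-centres. Hence it descends to $T_2$.
\end{proof}

From now on we identify $F'=F$, $T_2'=T_2$ and $A'=A$. The cocycles $\omega$ and $\omega'$ both give circle-valued functions on $T_2$, and we must show that they have the same class in $H^2(F,A)$.

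\subsection{The bundle of intertwiners}
For $\chi\in T_2$, put
\[\U_\chi=\{U\in \mathrm U(N):U\pi_\chi(x)U^*=\pi'_\chi(\phi(x))\text{ for all }x\in C^*(G)\}.\]
For $\chi\in T_0$, the two representations are irreducible and have the same kernel. So these sets form a circle bundle over $T_0$. The union of the sets $\{\chi\}\times\U_\chi$ is closed. Hence every $\U_\chi$ is non-empty, and $\U_\chi$ lies in an arbitrarily small neighbourhood of $\U_{\chi_0}$ when $\chi$ is close to $\chi_0$. Each $U\in\U_\chi$ satisfies $UB_\chi U^*=B'_\chi$, and two such unitaries differ by a unitary of $B_\chi$. Define
\[\Theta_f:\U_\chi\to\U_{f\chi},\qquad \Theta_f(U)=\rho'_f(\chi)U\rho_f(\chi)^*.\]

Let $\mu_N$ be the group of $N$th roots of unity. The sets $\Sh_\chi=\U_\chi\cap \mathrm{SU}(N)$ form a principal $\mu_N$-bundle $\Sh$ over $T_0$. We extend it to $T_1$.

Let $\chi_0$ be a mirror point, with reflection $s$. The traceless elements of $B_{\chi_0}$ are the multiples of $\rho_s(\chi_0)$, and likewise for $B'_{\chi_0}$. So $\Theta_s$ acts on $\U_{\chi_0}$ as a scalar. It follows that, as $\chi\in T_0$ tends to $\chi_0$, each element of $\Sh_\chi$ is at distance $o(1)$ from exactly one element of $\Sh_{s\chi}$. We glue $\Sh$ across the mirrors by this matching.

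\begin{proposition}\label{pro:monodromy}
The bundle $\Sh$ has trivial monodromy around every meridian of $T_2\setminus T_1$.
\end{proposition}

\begin{proof}
Fix $\chi_0\in T_2\setminus T_1$, and consider small circles around $\chi_0$ in the normal plane.

\emph{Rotation groups.} Let $F_{\chi_0}$ be generated by the rotation $f$ through $2\pi/m$. Rescale $\rho_f(\chi_0)$ and $\rho'_f(\chi_0)$ to unitaries $\rho$ and $\rho'$ of order $m$. Their non-trivial powers are traceless, so both have each $m$th root of unity as an eigenvalue of multiplicity $N/m$. Let $p_1,\dots,p_m$ be the spectral projections of $\rho$, and fix $U_0\in\U_{\chi_0}$. Then $\rho p_j=\zeta_jp_j$ and $\rho'U_0p_j=\zeta_j'U_0p_j$, where $(\zeta_j)$ and $(\zeta'_j)$ both list the $m$th roots of unity.

Parametrise the circle by $\theta\in\R$ so that $f$ adds $1$ to $\theta$, and let $U(\theta)$ be a continuous section of $\Sh$ along this path. Below, $o(1)$ is uniform in $\theta$ as the radius tends to $0$. The unitary $U(\theta+1)$ is a scalar multiple of $\Theta_f(U(\theta))$. Since $\det\rho=\det\rho'$, continuity in $\theta$ gives a constant $\lambda\in\mu_N$ with
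\[U(\theta+1)=\lambda\rho'U(\theta)\rho^*+o(1).\]
The monodromy is therefore $\lambda^m$.

Projecting onto the torus $\U_{\chi_0}$, write $U(\theta)=U_0\sum_jz_j(\theta)p_j+o(1)$ with continuous $z_j:\R\to\T$. Since $\det U(\theta)=1$, the product $\prod_jz_j(\theta)$ is constant up to $o(1)$. On the other hand, $z_j(1)=\lambda\zeta'_j\overline{\zeta_j}z_j(0)+o(1)$. Taking the product over $j$ gives $\lambda^m=1+o(1)$. So $\lambda^m=1$ for a small radius.

\emph{Dihedral groups.} Let $F_{\chi_0}$ have order $2m$, and let $s_1,s_2$ be the reflections in the walls of a chamber. On a ball about $\chi_0$, multiply $\Theta_{s_i}$ by a continuous scalar function to get a map $\Theta_i$ which preserves determinants. It induces an automorphism of $\Sh$ covering $s_i$. After multiplying by an element of $\mu_N$, we may assume that this automorphism is the identity over the $i$th wall. Then $\Theta_i$ is the identity on $\U_\chi$ for $\chi$ in that wall. By compactness, $\Theta_i$ fixes some $U_i\in\U_{\chi_0}$.

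A section of $\Sh$ over the arc in the closed chamber is continued round the circle by applying $\Theta_2,\Theta_2\Theta_1,\dots$. So the monodromy is $(\Theta_2\Theta_1)^{\pm m}$. This is multiplication by a continuous $\mu_N$-valued function on the ball, and we may compute it at $\chi_0$.

Let $\rho_i$ be a multiple of $\rho_{s_i}(\chi_0)$ with $\rho_i^2=1$, and put $\rho_i'=U_i\rho_iU_i^*$. At $\chi_0$ we have $\Theta_i(U)=\rho_i'U\rho_i^*$. The scalars $\varepsilon=(\rho_2\rho_1)^m$ and $\varepsilon'=(\rho_2'\rho_1')^m$ are conjugate to their inverses, so they are signs. The monodromy is $\varepsilon\varepsilon'$.

If $\varepsilon=\varepsilon'=-1$ we are done. Otherwise one of the isomorphic algebras $B_{\chi_0}$, $B'_{\chi_0}$ is the group algebra of the dihedral group, so $B'_{\chi_0}$ has a character $\kappa$. As $U_1^*U_2\in B_{\chi_0}$, the characters $\kappa\circ\operatorname{Ad}U_1$ and $\kappa\circ\operatorname{Ad}U_2$ of $B_{\chi_0}$ coincide. This character takes the value $\kappa(\rho_i')$ at $\rho_i$ for both $i$. Hence $\varepsilon=\varepsilon'$.
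\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
The map $\pi_1(T_1)\to\pi_1(T_2)$ is onto, and its kernel is normally generated by meridians. By Proposition~\ref{pro:monodromy}, the monodromy of $\Sh$ is a homomorphism $\pi_1(T)\to\mu_N$. For a suitable $a\in A$, it is inverse to the monodromy of the $N$th roots of the function $a$. Multiplying local sections of $\Sh$ by local $N$th roots of $a$, we obtain a continuous choice of $U(\chi)\in\U_\chi$ on $T_0$. It satisfies $\det U=a$, and $U(s\chi)-U(\chi)\to0$ as $\chi$ tends to a mirror point with reflection $s$.

Define $c_f:T_0\to\T$ by $\Theta_f(U(\chi))=c_f(f\chi)U(f\chi)$. Taking determinants shows that $c_f^N$ extends continuously to $T_2$. So $c_f$ has one-sided limits at each mirror point, and these agree by the matching property of $U$. Thus $c_f$ extends continuously to $T_1$. Its winding number around each meridian is zero, because that of $c_f^N$ is. It therefore defines a class $[c_f]\in H^1(T_2;\Z)=A$.

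By \eqref{eq:rho}, $\Theta_f\Theta_g=\omega(f,g)\overline{\omega'(f,g)}\,\Theta_{fg}$. Passing to classes in $A$, written additively, gives
\[\omega(f,g)-\omega'(f,g)=f[c_g]-[c_{fg}]+[c_f].\]
So $G$ and $H$ are equivalent extensions of $F$ by $A$.\qed

\section{Torsion-free groups with isomorphic $C^*$-algebras}\label{sec:flex}

We now turn to our main result.

\begin{theorem}\label{thm:main}
There is a $C^*$-algebra $\mathcal E$ with the following property. For every countable torsion-free amenable group $\Lambda$ there are groups $\Lambda\le G\le\Gamma$ such that:
\begin{enumerate}
\item $\Gamma=G\rtimes\Z$ is finitely generated, torsion-free and amenable, and it is left-orderable or elementary amenable whenever $\Lambda$ is;
\item $G$ is simple and $I(G)\cong\W$;
\item $C^*(\Gamma)\cong\mathcal E$, by an isomorphism which takes $\tr$ to a tracial state of $\mathcal E$ that does not depend on $\Lambda$.
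\end{enumerate}
\end{theorem}

We construct the groups first. We then show that $I(G)$ is simple, monotracial, $KK$-contractible and $\ZZ$-stable, and finally pass to $\Gamma$.

\subsection{The groups $G$ and $\Gamma$}
Being torsion-free, amenable, elementary amenable or left-orderable passes to subgroups, extensions and directed unions. For this reason all the constructions below preserve each of the four properties.

For a group $K$, consider the compactly supported right-continuous step functions $\R\to K$ with finitely many jumps, all at dyadic points. Let $S(K)$ be the semidirect product of this group with $S(1)=\langle x\mapsto x+1,\ x\mapsto2x\rangle$. Write $K^{(j)}$ for the copy of $K$ on $[j,j+1)$, and identify $K$ with $K^{(0)}$. Then $K$ and $S(1)$ generate $S(K)$. For $g\in K$, the elements $g$, $g^{(1)}$ and $gg^{(1)}$ are conjugate. In particular, $g=(gg^{(1)})(g^{(1)})^{-1}$ is a commutator in $S(K)$.

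Let $\F$ be a functor on countable groups and injective homomorphisms. Suppose that it comes with natural inclusions $K\le\F(K)$, and that $K$ and $\F(1)$ generate $\F(K)$. For integers $m\le n$, put $\F_{m,n}=\F^{n-m}(1)$. Embed it in $\F_{m,n+1}$ by the natural inclusion, and in $\F_{m-1,n}$ by applying $\F^{n-m}$ to $1\to\F(1)$. These maps commute by naturality. The direct limit $\F_\infty$ has an automorphism which identifies $\F_{m,n}$ with $\F_{m+1,n+1}$. By induction, $\F_\infty$ is generated by the groups $\F_{n,n+1}$. So $\F_\infty\rtimes\Z$ is generated by $\F_{0,1}=\F(1)$ and $\Z$.

Apply this to the functor $P\mapsto P\wr K$, and call the resulting group $\F_\infty\rtimes\Z$ by the name $H(K)$. This is Hall's wreath power extended by its shift. It is functorial in $K$, and is generated by $K=\F_{0,1}$ and $H(1)=\Z$. It contains $\F_{-1,1}=K\wr K$, with acting group $K$ and with base factors conjugate to $K$.

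For $n\ge2$, take the rational Heisenberg group with elements $x(u)y(v)z(c)$, where $u,v\in\Q^n$ and $c\in\Q$, the elements $z(c)$ are central, and
\[x(u)y(v)x(u)^{-1}=y(v)z(\langle u,v\rangle).\]
Let $E_n$ be its semidirect product with $\Q_{>0}^\times\times\langle r\rangle$. Here $q\in\Q_{>0}^\times$ multiplies $u$ and $c$ by $q$ and fixes $v$, while $r$ has infinite order and permutes the coordinates of $u$ and $v$ cyclically. The group $E_n$ has a finite series with torsion-free abelian quotients.

Given $\Lambda$, enumerate $P=S(\Lambda\times\bigoplus_nE_n)$ as $p_0,p_1,\dots$. Define $f\in P^\Z$ by $f(2^i)=p_i$, and $f=1$ elsewhere. Let $L\le P^\Z\rtimes\Z$ be generated by $f$ and the shift. The supports of two distinct translates of $f$ meet in at most one point. So $L$ is an extension of a subgroup of $\bigoplus_\Z P$ by a metabelian group, and it contains a copy of $[P,P]$. Thus $L$ is finitely generated and contains $\Lambda$ and every $E_n$. It inherits the two amenability properties from this extension, and the other two from $P^\Z\rtimes\Z$.

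Finally, take
\[\F(K)=S(H(K\times L)),\qquad G=\F_\infty,\qquad \Gamma=G\rtimes\Z .\]
The group $\F(1)$ is finitely generated, so Theorem~\ref{thm:main}(1) holds. Put $G_m=\F_{-m,m}$ for $m\ge1$. These groups contain $L$ and increase to $G$. For $K=G_m$ we have:
\begin{itemize}
\item[(S)] the inclusion $K\le G$ extends to an embedding of $S(K)$ in $G$;
\item[(W)] $G$ contains a copy of $K\wr K$ whose acting group is $K$ and whose base factors are conjugate to $K$.
\end{itemize}

\begin{lemma}\label{lem:simple}
If $k\in G\setminus\{1\}$, then every element of $G$ is a product of four conjugates of $k^{\pm1}$. Every element of $\Gamma\setminus G$ has infinitely many $G$-conjugates.
\end{lemma}

\begin{proof}
By (S), a given element is a commutator in some $K=G_m$ which contains $k$. If $x,y$ lie in one base factor in (W), then $[x,y]=[[x,k],y]$. This proves the first claim, and shows that $G$ is simple.

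An element of $\Gamma\setminus G$ with finitely many $G$-conjugates would centralise $G$, because $G$ is infinite and simple. Some non-zero power of the shift would then be inner, and so would preserve $\bigcup_m\F_{m,n}$ for all large $n$. This is impossible, since these subgroups increase strictly with $n$ and the shift raises $n$ by one.
\end{proof}

\subsection{The ideal $I(G)$}
Write $I=I(G)$. We begin by cutting a positive element down to the diagonal.

\begin{lemma}\label{lem:cut}
Let $b\in C^*(G)_+$ be non-zero and let $n\ge2$. There are copies $E^1,\dots,E^k\le G$ of $E_n$ which generate their direct product and have the following property. If $w_i\in E^i$ is the copy of $z(1)$, and
\[U=\{\chi:|\chi(w_1)+1|<1,\ |\chi(w_i)-1|<1\text{ for }2\le i\le k\},\]
then $[U]\le[b]$.
\end{lemma}

\begin{proof}
Assume $\tr(b)=1$. Choose a self-adjoint $b'\in\C G$ with $\tr(b')=1$ and $\|b-b'\|<1/2$. Let $g_1=1,g_2,\dots,g_k$ be its support, contained in $K=G_m$. In (W), let $E^1$ be a copy of $E_n$ in the base factor at $1$, and put $E^i=g_iE^1g_i^{-1}$.

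Let $f\ge0$ have open support $U$. For $i\ge2$, the function $g_ifg_i^{-1}$ is supported where $|\chi(w_i)+1|<1$, so $fg_if=0$. Thus $fb'f=f^2$, and $fbf\ge f^2/2$. Hence $f\precsim b$.
\end{proof}

\begin{proposition}\label{pro:simple}
The algebra $I$ is simple.
\end{proposition}

\begin{proof}
Let $\pi$ be a representation of $C^*(G)$ which kills some non-zero $b\ge0$. We show that $\pi$ is trivial. Apply Lemma~\ref{lem:cut}. Let $Z\subseteq\widehat\Q^k$ be the spectrum of $\pi$ on the product of the subgroups $z(\Q)\le E^i$. It is closed, disjoint from $U$, and invariant under scaling each coordinate separately by $\Q^\times_{>0}$.

For $\chi\in\widehat\Q$, the closure of $\Q^\times_{>0}\chi$ is a closed subsemigroup of a compact group, and hence a subgroup. If $\chi$ is non-trivial, this subgroup has trivial annihilator, so it is $\widehat\Q$. Therefore, if some point of $Z$ had a non-trivial first coordinate, $Z$ would contain a point with $\chi(w_1)=-1$ and all other coordinates trivial. That point lies in $U$, a contradiction. So $\pi(w_1)=1$, and $\pi$ is trivial by Lemma~\ref{lem:simple}.
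\end{proof}

\begin{proposition}\label{pro:trace}
The algebra $I$ is monotracial, with tracial state $\tr|_I$.
\end{proposition}

\begin{proof}
For a finite set $F\subseteq G$, put $p_F=|F|^{-1}\sum_{g\in F}g$ and
\[e_F=1-p_F^*p_F=\frac1{2|F|^2}\sum_{g,h\in F}(g-h)^*(g-h)\in I.\]
Along a right F{\o}lner sequence, $\|p_F(1-g)\|\to0$ for each $g$. So these positive contractions form an approximate unit for $I$. Since $\tr(e_F)=1-1/|F|$, the functional $\tr|_I$ is a state.

Let $\tau$ be a densely defined lower semicontinuous trace on $I$, and put $\|x\|_\tau=\tau(x^*x)^{1/2}$. We show that $\tau$ is bounded. The element $w=z(1)\in E_2$ is conjugate to $w^j$ for every $j\ge1$. On $I(\langle w\rangle)=C_0(\T\setminus\{1\})$, the trace is given by a Radon measure $\mu$. The function $f(\lambda)=\max(0,1-2\operatorname{Re}\lambda)$ has compact support in $\T\setminus\{1\}$, and $\int f(\lambda^j)\,d\mu=\tau(f(w))<\infty$ for all $j\ge1$. For $\lambda\ne1$, we have
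\[\liminf_J\frac1J\sum_{j=1}^Jf(\lambda^j)\ge1.\]
By Fatou's lemma, $\mu$ is finite. Hence $C=\|1-w\|_\tau<\infty$.

The function $g\mapsto\|1-g\|_\tau$ is subadditive, symmetric and conjugation invariant. By Lemma~\ref{lem:simple}, it is at most $4C$. So $\tau(e_F)\le8C^2$ for all $F$, and $\tau$ is bounded by lower semicontinuity.

It remains to find the extreme tracial states $\tau$ of $C^*(G)$. Fix $g\in G$. For large $m$, (S) gives an element $g_m$ which commutes with $G_m$, such that both $g_m$ and $gg_m$ are conjugate to $g$. In the factor representation of $\tau$, every weak limit point of $(g_m)$ is central, and so equals $\tau(g)$. Hence $\tau(g)=\tau(g)^2$. Thus $\tau|_G$ is the indicator function of a normal subgroup, and $\tau$ is either $\tr$ or the trivial character. It follows that every bounded trace on $I$ is a multiple of $\tr|_I$.
\end{proof}

\begin{proposition}\label{pro:K}
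The algebra $I$ is $KK$-contractible.
\end{proposition}

\begin{proof}
By (S), for each finitely generated $B\le G$ there are $s,d\in G$ such that $sBs^{-1}$ commutes with $B$ and $dbd^{-1}=b\,sbs^{-1}$ for all $b\in B$. This says that $G$ is mitotic, and mitotic groups have zero reduced integral homology \cite{BDH}. So $BG$ has the $K$-homology of a point.

As $G$ is torsion-free and amenable, the assembly map $K_*(BG)\to K_*(C^*(G))$ is an isomorphism \cite{HK}. Hence $K_*(I)=0$. The algebra $C^*(G)$ satisfies the UCT \cite{Tu}, and therefore so does $I$.
\end{proof}

\subsection{Absorption of the Jiang--Su algebra}
We place an order zero map in a subgroup that commutes with the given data. Its defect cannot vanish, because that subgroup has a trivial representation. So we split the defect into a part near the trivial representation and parts away from it. The first is made small by translations in $S(K)$, and the others by normalisers in the Heisenberg group.

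\begin{proposition}\label{pro:Z}
The algebra $I$ is $\ZZ$-stable.
\end{proposition}

\begin{proof}
We verify the condition of Theorem~\ref{thm:tools}(1) for given $n,\epsilon,\mathcal X,a,b$. After a small perturbation and a decrease of $\epsilon$, we may assume that $a$ and $\mathcal X$ lie in some $C^*(G_m)$. The map $\varphi$ will commute with this algebra. Put $a_0=(a^2-\epsilon)_+$. Then $(a^2-a\varphi(1)a-\epsilon)_+\le a_0(1-\varphi(1))$, so it is enough to prove
\begin{equation}\label{eq:goal}
[a_0(1-\varphi(1))]\le[b].
\end{equation}

\emph{Step 1: choices.} Take $E^i$, $w_i$ and $U$ from Lemma~\ref{lem:cut}, and let $V=\langle w_1,\dots,w_k\rangle$. Suppose $Y\subseteq U$ is non-empty and open in $\widehat V$, and $c_Y\ge0$ has open support $Y$. By Proposition~\ref{pro:simple}, $a^2$ is within $\epsilon$ of a finite sum $\sum x_i^*c_Yx_i$ with $x_i\in\C G$. Hence, for all large $M$ and $l$,
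\begin{equation}\label{eq:full}
a_0\precsim c_Y^{\oplus M}\quad\text{over }C^*(G_l).
\end{equation}
We make the following choices, in this order.
\begin{itemize}
\item Disjoint non-empty open sets $U',U''\subseteq U$, and a non-empty open set $U_0$ with closure in $U'$.
\item A power $M\ge2$ of two for which \eqref{eq:full} holds with $Y=U_0$.
\item A number $\eta\in(0,1)$ such that $O=\{\chi\in\widehat V:|\chi(w_i)-1|<\eta\text{ for all }i\}$ satisfies $U_0O^{M-1}\subseteq U'$. Note that $O\cap U_0=\emptyset$.
\item Pairwise disjoint non-empty open sets $U_{p,v}\subseteq U''$. Here $p$ runs over the pairs $(j,i)$ with $0<|j|<M$ and $1\le i\le k$. The index $v$ runs over the set $\Sigma\subseteq\Z^n$ of standard basis vectors $e_1,\dots,e_n$ and their non-zero differences.
\item An integer $M'$ for which \eqref{eq:full} holds with every $Y=U_{p,v}$. Put $\delta=\eta/(4\,M'!)$.
\item A group $K=G_l$, with $l\ge m$, which contains all the $E^i$ and over which all these subequivalences hold.
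\end{itemize}

\emph{Step 2: the order zero map.} We work in $S(K)\le G$. For $p=(j,i)$, let $E^p$ and $w_p$ be the copies of $E^i$ and $w_i$ in $K^{(j)}$. Let $\Delta:E_n\to\prod_pE^p$ be the diagonal embedding. The group $\prod_pE^p$ commutes with $K$.

Identify the dual of $\Delta y(\Z^n)$ with $\T^n$. The normaliser $t=\Delta(r)$ permutes the coordinates cyclically. Put
\[R=\{\chi\in\T^n:|\chi(\Delta y(v))-1|<\delta\text{ for some }v\in\Sigma\}.\]
Let $\Omega\subseteq\T^n$ be the open set on which no coordinate equals $1$ and the first coordinate has strictly the largest argument in $(0,2\pi)$. Its $n$ translates under $t$ are disjoint. They cover the compact invariant set $\T^n\setminus R$, so $\Omega\setminus R$ is compact.

Choose $f\in C_0(\Omega)$ with $0\le f\le1$ and $f=1$ on $\Omega\setminus R$. Define $\varphi$ on matrix units by
\[\varphi(e_{\alpha\beta})=t^\alpha ft^{-\beta},\qquad 0\le\alpha,\beta<n.\]
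The elements $x_\alpha=t^\alpha f^{1/2}$ satisfy $x_\alpha^*x_\beta=0$ for $\alpha\ne\beta$ and $x_\alpha^*x_\alpha=f$. So $\varphi$ is completely positive, contractive and of order zero. It takes values in $I$ and commutes with $C^*(K)$. The open support of $1-\varphi(1)$ lies in $R$.

In the dual of the abelian group generated by $\Delta y(\Z^n)$ and the $w_p$, the set $R$ is covered by
\begin{align*}
R_0&=\{\chi:|\chi(w_p)-1|<\eta\text{ for all }p\},\\
R_{p,v}&=\{\chi:|\chi(w_p)-1|>\eta/2,\ |\chi(\Delta y(v))-1|<\delta\}.
\end{align*}
This abelian group commutes with $K$. Therefore \eqref{eq:full} gives
\begin{equation}\label{eq:split}
[a_0(1-\varphi(1))]\le M[U_0\cap R_0]+\sum_{p,v}M'[U_{p,v}\cap R_{p,v}].
\end{equation}

\emph{Step 3: the first term.} Write a character of $\bigoplus_jV^{(j)}$ as a sequence $(\chi^{(j)})$ in $\widehat V$. The translates of $U_0\cap R_0$ by $h=0,\dots,M-1$ are the sets
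\[\{\chi:\chi^{(h)}\in U_0,\ \chi^{(j)}\in O\text{ for }0<|j-h|<M\}.\]
They are disjoint, since $O\cap U_0=\emptyset$. All of them lie in $\{\chi:\chi^{(0)}\cdots\chi^{(M-1)}\in U'\}$. This last set is the copy of $U'$ for the constant $V$-valued functions on $[0,M)$, so it is conjugate to $U'$ by a dilation. Hence $M[U_0\cap R_0]\le[U']$.

\emph{Step 4: the other terms.} Fix $p$ and $v$. Choose $u\in\Q^n$ with $\langle u,v\rangle=1/M'!$. Let $s$ and $w'$ be the copies of $x(u)$ and $z(1/M'!)$ in $E^p$. Then $s$ commutes with $V$, $w_p$ and $w'$, and it conjugates $\Delta y(v)$ to $\Delta y(v)w'$. The conjugate of $U_{p,v}\cap R_{p,v}$ by $s^h$ is therefore
\[\{\chi\in U_{p,v}:|\chi(w_p)-1|>\eta/2,\ |\chi(\Delta y(v))\chi(w')^h-1|<\delta\}.\]
These sets are disjoint for $h=1,\dots,M'$. Indeed, a common point of two of them would satisfy $|\chi(w')^d-1|<2\delta$ for some $1\le d<M'$. Since $d$ divides $M'!$, this would give $|\chi(w_p)-1|<2\delta M'!=\eta/2$. Hence $M'[U_{p,v}\cap R_{p,v}]\le[U_{p,v}]$.

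The right-hand side of \eqref{eq:split} is thus at most $[U']+\sum_{p,v}[U_{p,v}]\le[U]\le[b]$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Part (1) was checked in the construction. Part (2) follows from Lemma~\ref{lem:simple}, Propositions~\ref{pro:simple}--\ref{pro:Z} and Theorem~\ref{thm:tools}(2).

For (3), let $J=I\rtimes\Z$ be the kernel of $C^*(\Gamma)\to C^*(\Z)$. We claim that $J\cong\W$. It is $\ZZ$-stable by Theorem~\ref{thm:tools}(3), and $KK$-contractible by the Pimsner--Voiculescu sequence and the UCT.

No non-zero power of the shift is implemented by a unitary multiplier of $I$. Otherwise it would be inner on the von Neumann algebra of $G$. Some unitary in the von Neumann algebra of $\Gamma$, supported on a non-trivial coset of $G$, would then commute with $G$. Its Fourier coefficients would be constant on $G$-conjugacy classes, contradicting Lemma~\ref{lem:simple}. So $J$ is simple by Kishimoto's theorem \cite{Kis}.

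The approximate unit $(e_F)$ of $I$ is also one for $J$. By Proposition~\ref{pro:trace}, every densely defined lower semicontinuous trace on $J$ is therefore bounded. A tracial state of $J$ extends to a tracial state $\tau$ of $C^*(\Gamma)$ which equals $\tr$ on $G$. For $\gamma\in\Gamma\setminus G$, the infinitely many $G$-conjugates of $\gamma$ lie in one coset of $G$. They are thus orthonormal in $L^2(\tau)$, and Bessel's inequality gives $\tau(\gamma)=0$. So $\tau=\tr$, and $J$ is monotracial. Theorem~\ref{thm:tools}(2) now gives $J\cong\W$.

The faithful trace $\tr$ has norm one on $J$, so $J$ is essential in $C^*(\Gamma)$. We thus have an essential extension
\[0\longrightarrow\W\longrightarrow I(\Gamma)\longrightarrow I(\Z)\longrightarrow0 .\]
The algebra $I(\Z)\cong C_0(\R)$ embeds in $I(G)\cong\W$, and $K_0(C_0(\R))=0$. By Theorem~\ref{thm:tools}(4), there is only one such extension up to unitary equivalence. Let $\mathcal E$ be the unitisation of its middle term. Then $C^*(\Gamma)\cong\mathcal E$ by an isomorphism taking $J$ to $\W$. It takes $\tr$ to the unique tracial state of $\mathcal E$ which has norm one on $\W$.\qed

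\subsection{Groups and groupoids that are not $C^*$-superrigid}

\begin{corollary}\label{cor:main}
There is a family $(\Gamma_i)_{i\in\R}$ of pairwise non-isomorphic, finitely generated, left-orderable, elementary amenable groups with the following properties.
\begin{enumerate}
\item The algebras $C^*_r(\Gamma_i)$ are all isomorphic.
\item The groups $\Gamma_i*\Z$ are torsion-free and pairwise non-isomorphic, and their reduced $C^*$-algebras are simple and all isomorphic.
\item Let $\mathcal G$ be a non-empty principal ample Hausdorff groupoid, and let $i\ne j$. There is a diagonal-preserving isomorphism $C^*_r(\mathcal G\times\Gamma_i)\cong C^*_r(\mathcal G\times\Gamma_j)$. Over no commutative integral domain with identity is there a diagonal-preserving ring isomorphism between the Steinberg algebras of these two groupoids.
\end{enumerate}
\end{corollary}

\begin{proof}
There are continuum many non-isomorphic two-generator central extensions of $\Z\wr\Z$ by free abelian groups \cite{H54}. They are solvable and left-orderable. Apply Theorem~\ref{thm:main} to each of them. A countable group has only countably many finitely generated subgroups, so continuum many isomorphism types of $\Gamma$ occur. This gives the family, and (1).

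The isomorphisms in (1) preserve the canonical traces, so they induce isomorphisms of the reduced free products with $C^*(\Z)$. These are simple by \cite{PS}. The groups $\Gamma_i$ are freely indecomposable and not cyclic, so the uniqueness of the Grushko decomposition distinguishes the groups $\Gamma_i*\Z$. This proves (2).

For (3), use $C^*_r(\mathcal G\times\Gamma_i)=C^*_r(\mathcal G)\otimes C^*_r(\Gamma_i)$. The isotropy groups of $\mathcal G\times\Gamma_i$ are copies of $\Gamma_i$. Their group rings over an integral domain have no zero-divisors and only trivial units, by left-orderability. So \cite[Corollary~3.2]{CR} shows that a diagonal-preserving ring isomorphism would force $\Gamma_i\cong\Gamma_j$.
\end{proof}

\begin{remark}
For a specific pair, take $\Lambda$ to be first the trivial group and then the Hantzsche--Wendt group, which is torsion-free but not left-orderable. The two groups $\Gamma$ have isomorphic $C^*$-algebras, and only the first is left-orderable.

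Theorems~\ref{thm:rigid} and~\ref{thm:main} do not decide the superrigidity problem for torsion-free nilpotent or polycyclic groups. We also do not obtain a finitely presented counterexample.
\end{remark}

\end{document}
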